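\documentclass[twoside]{IEEEtran}
\usepackage{amsmath,amssymb}

\def\C{\mathbb{C}}
\def\Hs{\mathcal{H}}
\def\A{\mathcal{A}}
\def\Os{\mathcal{O}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\qed}{\hfill$\Box$\par}

\newtheorem{THEO}{Theorem}
\newtheorem{LEMM}{Lemma}
\newtheorem{DEFI}{Definition}
\newtheorem{EXAMPLE}{Example}

\begin{document}

\title{The Satisfiability Threshold of Random Quantum 3-SAT via Bipartite Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
In quantum 3-SAT, each of $m$ clauses forbids one direction in the state space of three out of $n$ qubits.
For random clauses, a satisfying product state exists up to the density $m/n \approx 0.9179$ at which the clauses can no longer be matched to distinct qubits.
It has been an open problem whether entangled states keep the instance satisfiable at higher densities.
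In this paper, we prove that they do not, and so determine the satisfiability threshold exactly.
As random clauses are added one at a time, with probability $1-O(1/n)$ satisfiability is lost at the very clause at which Hall's condition first fails.
Until then, the solution space has a basis of product states, and we give a formula for its dimension.
The proof rests on a recursive splitting of the bipartite graph that links the clauses with the qubits.
\end{abstract}

\section{Introduction}
\label{sec:intro}

{\em Quantum $k$-SAT} was introduced by Bravyi~\cite{Bravyi} as the quantum counterpart of Boolean satisfiability.
An instance consists of $m$ rank-one projectors, each acting on $k$ out of $n$ qubits, and it is satisfiable if some nonzero state is annihilated by all of them.
The problem can be solved efficiently for $k=2$~\cite{Bravyi} and is $\mathrm{QMA}_1$-complete for $k=3$~\cite{GN}.

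Laumann, Moessner, Scardicchio, and Sondhi~\cite{LMSS} began the study of random instances, in which both the $k$-tuples and the forbidden directions are drawn uniformly.
The central problem is to find the density $\alpha = m/n$ at which such instances stop being satisfiable.
For $k=2$ the answer is $1/2$~\cite{LMSS}.
For $k \ge 3$, Laumann et al.~\cite{LLMSS} showed that a satisfying {\em product} state exists precisely when the clauses can be matched to distinct qubits, and Lee et al.~\cite{LMRV} later gave a detailed proof.
For $k=3$, such a matching exists up to the density $\alpha^* \approx 0.9179$~\cite{FP,FM}.

Upper bounds are harder to obtain, because they must exclude entangled states as well.
Bravyi, Moore, and Russell~\cite{BMR} proved that random quantum 3-SAT is unsatisfiable for $\alpha > 3.594$.
More recently, Ravelomanana~\cite{Rav} derived upper bounds by a slice-rank drift argument, and Chan and Xu~\cite{CX} gave a strong refutation algorithm at constant density.
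These works leave open whether there is an {\em entangled phase}, that is, a range of densities with solutions but no product solutions.
Such a phase does occur for larger $k$~\cite{AKS,SMLM}.
According to~\cite{LMRV}, it is known to exist for $k \ge 7$, while the cases $3 \le k \le 6$ are undecided.
Even below $\alpha^*$, it has not been known whether the product solutions span the solution space; in experiments on small instances they sometimes fail to~\cite{LMRV}.

This paper settles these questions for $k=3$.
The satisfiability threshold exists and equals $\alpha^*$, there is no entangled phase, and below the threshold the solution space has a basis of product states.

Our approach has parallels with the analysis of distributed compressive sensing by Duarte, Wakin, Baron, Sarvotham, and Baraniuk~\cite{DWBSB}.
They showed that the null space of a block-structured Gaussian matrix is governed by Hall's condition on a bipartite dependency graph.
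In their argument, a matching allows a nonsingular matrix to be built one row and column at a time, each time with a fresh random entry in the corner, and a subset that violates Hall's condition gives the converse.
They also use a fresh random measurement to reject a finite list of candidates.

The solutions of a quantum 3-SAT instance also form the null space of a structured Gaussian matrix.
This matrix has $2^n$ columns, however, and each Gaussian entry is repeated $2^{n-3}$ times, so its zero pattern says little about its rank.
We therefore run an induction on the much smaller graph of clauses and qubits.
Our new step is to remove a qubit that lies in at most two clauses, and to follow {\em both} ways of matching it.
This splits the solution space, entangled states included, into the solution spaces of two smaller instances.
The recursion can be blocked only by a dense set of clauses that we call a {\em knot}, and random instances with $k=3$ and $m \le 4n/3$ are unlikely to contain one.

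In Section~\ref{sec:model}, we define the model.
Section~\ref{sec:results} states our results, which are proved in Section~\ref{sec:central} and two appendices.

\section{Quantum Satisfiability Models}
\label{sec:model}

In this section, we describe an instance by a bipartite graph together with a list of coefficients.
Clauses may have any size, because they shrink in the course of our proofs.

\subsection{Notation and Definitions}

Let $\Lambda$ be a set of $n$ qubits and $E$ a set of $m$ clauses.
An {\em interaction graph} $G$ is a bipartite graph with vertex classes $E$ and $\Lambda$.
The neighbors of a clause $e$ form its {\em support} $N(e) \subseteq \Lambda$.
For $F \subseteq E$ and $v \in \Lambda$, we write
$$
N(F) := \bigcup_{e \in F} N(e), \quad d_F(v) := |\{e \in F : v \in N(e)\}|.
$$
The {\em degree} of $v$ is $d_E(v)$.

For $\Gamma \subseteq \Lambda$, let $\Hs_\Gamma := \bigotimes_{v \in \Gamma} \C^2$, with $\Hs_\emptyset := \C$.
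We denote the standard basis of $\C^2$ by $\ket{0},\ket{1}$ and the dual basis by $\bra{0},\bra{1}$.

\begin{DEFI}
An {\em instance} on $G$ is a list $\Phi = (\phi_e)_{e \in E}$, where $\phi_e$ is a linear functional on $\Hs_{N(e)}$.
Its {\em solution space} is
$$
S(\Phi) := \{\psi \in \Hs_\Lambda : (\phi_e \otimes I)\psi = 0 \textrm{ for all } e \in E\},
$$
where $I$ is the identity on the qubits outside $N(e)$.
The instance is {\em satisfiable} if $S(\Phi) \neq \{0\}$.
\end{DEFI}

A clause with empty support is a scalar.
If that scalar is nonzero, then the instance is unsatisfiable.

The instances on $G$ form a vector space $\A(G)$.
A property holds for a {\em generic} instance if it holds outside the zero set of some nonzero polynomial on $\A(G)$.
It then holds with probability one for {\em Gaussian clauses}, whose coefficients are independent standard complex Gaussians.
Rescaling a clause does not change $S(\Phi)$, so Gaussian clauses are equivalent to the uniformly random projectors of~\cite{LMSS}.
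We define
\begin{equation}
R(G) := \min_{\Phi \in \A(G)} \dim S(\Phi).
\label{eq:R}
\end{equation}
The space $S(\Phi)$ is the null space of a matrix whose entries are linear in $\Phi$.
By considering a largest minor that is not identically zero, we see that a generic instance attains the minimum in (\ref{eq:R}), as observed in~\cite{LMSS}.

\subsection{Product Solutions and Matchings}

A {\em product state} is a vector $\bigotimes_{v \in \Lambda} p_v$ with each $p_v \in \C^2$ nonzero.
It belongs to $S(\Phi)$ if and only if $p = (p_v)_{v \in \Lambda}$ solves the equations
\begin{equation}
f_e(p) := \phi_e\Big(\bigotimes_{v \in N(e)} p_v\Big) = 0, \qquad e \in E.
\label{eq:f}
\end{equation}
In that case we call it a {\em product solution}.

A {\em matching} assigns to every clause a qubit in its support, with no qubit used twice.
By Hall's theorem~\cite{Hall}, a matching exists if and only if
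\begin{equation}
|N(F)| \;\ge\; |F| \quad \textrm{for all } F \subseteq E.
\label{eq:hall}
\end{equation}
A generic instance has a product solution if and only if (\ref{eq:hall}) holds~\cite{LLMSS,LMRV}.
For general graphs, however, this condition does not decide satisfiability.

\begin{EXAMPLE}
\label{ex:one}
Take $\Lambda = \{1,2,3\}$.
Let $G^{\mathrm{a}}$ have two clauses with support $\{1,2\}$ and two with support $\{2,3\}$.
Let $G^{\mathrm{b}}$ have four clauses with support $\{1,2,3\}$.
Both graphs violate (\ref{eq:hall}).
We will see that $R(G^{\mathrm{a}}) = 0$.
In contrast, an instance on $G^{\mathrm{b}}$ imposes only four linear equations on $\C^8$, and so $R(G^{\mathrm{b}}) = 4$.
Generically, all of its nonzero solutions are entangled.
\end{EXAMPLE}

\subsection{Knots}

The following definition separates the two graphs of Example~\ref{ex:one}.

\begin{DEFI}
For $F \subseteq E$, let $h(F)$ be the number of qubits $v$ with $d_F(v) \ge 3$.
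We call $F$ a {\em knot} if no qubit has $d_F(v) = 2$ and
$$
h(F) \;\ge\; \max\{1,\, |F|-1\}.
$$
The graph $G$ is {\em knot-free} if no subset of $E$ is a knot.
\end{DEFI}

A knot-free graph remains knot-free when we delete clauses or qubits of degree zero.
Every acyclic graph is knot-free.
Indeed, if $h(F) \ge 1$, then counting the edges between $F$ and these $h(F)$ qubits gives $3h(F) \le |F| + h(F) - 1$, and so $h(F) < |F|-1$.

\begin{EXAMPLE}
The four clauses of $G^{\mathrm{b}}$ form a knot with $h = 3$.
A knot in $G^{\mathrm{a}}$ could contain at most one clause through qubit $1$ and at most one through qubit $3$.
It would then have $h = 0$, and so $G^{\mathrm{a}}$ is knot-free.
\end{EXAMPLE}

\section{Exact Satisfiability Conditions}
\label{sec:results}

We first treat generic instances on a fixed graph, then random graphs, and finally arbitrary coefficients.

\subsection{Generic Instances on a Fixed Graph}

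The dimension of the solution space will be expressed through the integer
\begin{equation}
\chi(G) := \sum_{F \subseteq E} (-1)^{|F|} \prod_{v \in \Lambda} \big(2 - d_F(v)\big).
\label{eq:chi}
\end{equation}
Our first result describes the entire solution space when a matching exists.

\begin{THEO}
\label{theo:ach}
{\em (Achievable)}
Let $G$ be a knot-free interaction graph that satisfies (\ref{eq:hall}).
Then $R(G) = \chi(G) \ge 1$, and for a generic instance $\Phi$ on $G$, the space $S(\Phi)$ has a basis of product states.
\end{THEO}

Our second result shows that on such graphs, entanglement cannot make up for the lack of a matching.

\begin{THEO}
\label{theo:cnv}
{\em (Converse)}
Let $G$ be a knot-free interaction graph.
If $|N(F)| < |F|$ for some $F \subseteq E$, then $R(G) = 0$; that is, a generic instance on $G$ is unsatisfiable.
\end{THEO}

Both theorems are proved in Section~\ref{sec:central}.

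\begin{EXAMPLE}
Theorem~\ref{theo:cnv} gives $R(G^{\mathrm{a}}) = 0$.
If we delete one clause from $G^{\mathrm{a}}$, then (\ref{eq:hall}) holds.
Only the empty set and the three singletons then contribute to (\ref{eq:chi}), and Theorem~\ref{theo:ach} gives the dimension $8 - 3 \cdot 2 = 2$.
For $d$ clauses of size three that share one qubit and are otherwise disjoint, it gives
$$
\sum_{j=0}^d \binom{d}{j} (-1)^j (2-j)\, 4^{d-j} = 3^{d-1}(d+6).
$$
These three values agree with the ones computed in~\cite{BMR}.
\end{EXAMPLE}

\subsection{The Threshold of Random Quantum 3-SAT}

Fix $n \ge 3$ and draw an infinite sequence of independent Gaussian clauses, each supported on a uniformly random set of three qubits.
Let $\Phi^{(m)}$ denote the instance formed by the first $m$ clauses, and let $G^{(m)}$ be its interaction graph.

Let $\xi \approx 2.149$ be the positive solution of
$$
\xi(1-e^{-\xi}) = 3(1 - e^{-\xi} - \xi e^{-\xi}),
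$$
and set
\begin{equation}
\alpha^* := \frac{\xi}{3(1-e^{-\xi})^2} \approx 0.9179.
\label{eq:alpha}
\end{equation}
We use the following theorem of Fountoulakis and Panagiotou~\cite{FP} and of Frieze and Melsted~\cite{FM}: as $n \to \infty$, the probability that $G^{(\lfloor \alpha n \rfloor)}$ has a matching tends to one if $\alpha < \alpha^*$ and to zero if $\alpha > \alpha^*$.\footnote{It does not matter whether supports are drawn with or without replacement, since a repeated support occurs with probability $O(1/n)$.}
Our main result transfers this threshold to quantum satisfiability.

\begin{THEO}
\label{theo:main}
{\em (Exact threshold)}
With probability $1 - O(1/n)$, the following hold simultaneously for all $m \ge 0$:
\begin{enumerate}
\item $\Phi^{(m)}$ is satisfiable if and only if $G^{(m)}$ has a matching.
\item If $\Phi^{(m)}$ is satisfiable, then $S(\Phi^{(m)})$ has a basis consisting of $\chi(G^{(m)})$ product states.
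\end{enumerate}
In particular, for every fixed $\alpha > 0$ with $\alpha \neq \alpha^*$,
$$
\lim_{n \to \infty} \Pr\big[\Phi^{(\lfloor \alpha n \rfloor)} \textrm{ is satisfiable}\big] =
\begin{cases} 1, & \alpha < \alpha^*, \\ 0, & \alpha > \alpha^*. \end{cases}
$$
\end{THEO}

The proof appears in Appendix~\ref{app:main}.
One consequence is algorithmic.
We may answer ``unsatisfiable'' when $m > n$, and otherwise search for a matching in time $O(n^{3/2})$~\cite{HK}.
This classical test decides random quantum 3-SAT with error probability $O(1/n)$ for every $m$, including values at the threshold.

\subsection{Arbitrary Clauses}

Theorems~\ref{theo:ach} and~\ref{theo:cnv} concern generic coefficients.
Our last result shows that on a knot-free graph, entanglement is not needed for satisfiability with {\em any} coefficients.
We call a random clause $\phi_e$ {\em diffuse} if $\Pr[f_e(p) = 0] = 0$ for every fixed product state.

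\begin{THEO}
\label{theo:all}
{\em (Arbitrary clauses)}
Let $G$ be a knot-free interaction graph.
Then every satisfiable instance on $G$ has a product solution.
If the clauses are independent and diffuse, then with probability one the instance is satisfiable if and only if (\ref{eq:hall}) holds.
\end{THEO}

We prove Theorem~\ref{theo:all} in Appendix~\ref{app:all} by a different method, which also provides a second proof of Theorem~\ref{theo:cnv}.
Using Theorem~\ref{theo:all} in Appendix~\ref{app:main} shows that the threshold is $\alpha^*$ for every diffuse clause distribution.
Examples include real Gaussian clauses and tensor products of three independent one-qubit Gaussian functionals.
The clauses of classical random 3-SAT are not diffuse.

\section{Central Proof and Splitting of the Bipartite Graph}
\label{sec:central}

In this section, we prove Theorems~\ref{theo:ach} and~\ref{theo:cnv} by induction on the number of qubits.
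One operation on the graph will supply both an upper and a lower bound on the dimension of the solution space.

\subsection{Proof of Theorems~\ref{theo:ach} and~\ref{theo:cnv}}

Call a product solution {\em regular} if the $m \times 2n$ Jacobian matrix of the system (\ref{eq:f}) has rank $m$ at $p$.
Let $B(G)$ be the largest number of linearly independent regular product solutions that any instance on $G$ has.
Linear independence refers to the vectors $\bigotimes_v p_v \in \Hs_\Lambda$.

{\bf Construction of $G_0$ and $G_1$}:
Suppose that the qubit $v$ has degree at most two.
Give its clauses distinct names from $\{e_0,e_1\}$; if the degree is less than two, then one or both of $e_0,e_1$ are absent.
For $b \in \{0,1\}$, we obtain $G_b$ from $G$ as follows:
\begin{enumerate}
\item Delete the clause $e_{1-b}$, if it is present.
\item Delete the qubit $v$. The clause $e_b$, if it is present, now has support $N(e_b) \setminus \{v\}$.
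\end{enumerate}
We say that $G$ is {\em split at $v$}.
Each $G_b$ has $n-1$ qubits and at least $m-1$ clauses.
One can view $G_b$ as the matching problem that remains once $v$ has been assigned to $e_{1-b}$.

We rely on the following lemma, whose proof is given in Section~\ref{sec:split}.

\begin{LEMM}
\label{lemma:split}
Every interaction graph satisfies $B(G) \le R(G)$.
If $G$ is split at a qubit of degree at most two, then:
\begin{enumerate}
\item[\textsf{P1.}] If $G$ is knot-free, then so are $G_0$ and $G_1$.
\item[\textsf{P2.}] If $G$ has a matching, then so does $G_0$ or $G_1$.
\item[\textsf{P3.}] $\chi(G) = \chi(G_0) + \chi(G_1)$.
\item[\textsf{P4.}] $R(G) \le R(G_0) + R(G_1)$.
\item[\textsf{P5.}] $B(G) \ge B(G_0) + B(G_1)$.
\end{enumerate}
\end{LEMM}

{\bf Proof of Theorem~\ref{theo:cnv}:}
We first show by induction on $n$ that $R(G) = 0$ for every knot-free graph with $m \ge n+1$.
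Deleting clauses cannot decrease $R$, so at each step we may assume that $m = n+1$.

If $n = 0$, then the only clause is a scalar, and taking it to be nonzero shows that $R(G) = 0$.
Now let $n \ge 1$.
If every qubit had degree at least three, then $E$ would be a knot, because $h(E) = n = |E|-1 \ge 1$.
Thus some qubit has degree at most two, and we split $G$ there.
Each $G_b$ has $n-1$ qubits and at least $n$ clauses, and it is knot-free by \textsf{P1}.
The inductive hypothesis gives $R(G_0) = R(G_1) = 0$, and so $R(G) = 0$ by \textsf{P4}.

Now let $F$ be as in the theorem, and let $G'$ be the graph with clauses $F$ and qubits $N(F)$.
It is knot-free and has more clauses than qubits.
Therefore
$$
R(G) \le 2^{n - |N(F)|} R(G') = 0,
$$
as required. \qed

{\bf Proof of Theorem~\ref{theo:ach}:}
We show by induction on $n$ that every knot-free graph satisfies
\begin{equation}
B(G) = R(G) = \chi(G),
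\label{eq:equal}
\end{equation}
and that this number is positive when (\ref{eq:hall}) holds.

Suppose first that some set $F^*$ violates (\ref{eq:hall}).
Then $R(G) = 0$ by Theorem~\ref{theo:cnv}, and hence $B(G) = 0$.
To evaluate $\chi(G)$, we encode the set $F$ in (\ref{eq:chi}) by its indicator vector $t$:
$$
\chi(G) = \sum_{t \in \{0,1\}^E} (-1)^{\sum_e t_e} \prod_{v \in \Lambda} \Big(2 - \sum_{e :\, v \in N(e)} t_e\Big).
$$
Only $|N(F^*)| < |F^*|$ of the linear factors involve the variables $t_e$ with $e \in F^*$.
Each monomial in the expanded product therefore omits one of these variables, and its alternating sum over that variable is zero.
Thus $\chi(G) = 0$, and (\ref{eq:equal}) holds.

Suppose next that (\ref{eq:hall}) holds, so that $m \le n$.
If $n = 0$, then $m = 0$ and all three quantities in (\ref{eq:equal}) equal one.
If $n \ge 1$, then some qubit has degree at most two, since otherwise $h(E) = n \ge |E|$ and $E$ would be a knot.
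We split $G$ at this qubit.
By \textsf{P1}, the inductive hypothesis applies to $G_0$ and $G_1$.
Together with Lemma~\ref{lemma:split}, it gives
\begin{align*}
\chi(G) &= B(G_0) + B(G_1) \le B(G) \\
&\le R(G) \le R(G_0) + R(G_1) = \chi(G).
\end{align*}
This proves (\ref{eq:equal}).
By \textsf{P2}, one of $R(G_0)$ and $R(G_1)$ is positive, which completes the induction.

Finally, by Lemma~\ref{lemma:persist} below, a generic instance has $B(G)$ linearly independent product solutions.
Its solution space has dimension $R(G) = B(G)$, so they form a basis. \qed

\subsection{Proof of Lemma~\ref{lemma:split}}
\label{sec:split}

We begin with a standard fact about regular solutions.
Perturbation arguments of this kind were applied to product solutions in~\cite{LLMSS,LMRV}.

\begin{LEMM}
\label{lemma:persist}
Suppose that an instance $\Phi$ on $G$ has $r$ linearly independent regular product solutions.
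Then every instance $\Phi'$ close enough to $\Phi$ has $r$ such solutions, which tend to the given ones as $\Phi' \to \Phi$.
Moreover, a generic instance on $G$ has $r$ such solutions.
\end{LEMM}

{\bf Proof of Lemma~\ref{lemma:persist}:}
At each given solution the Jacobian has full row rank, so the implicit function theorem continues that solution to all nearby instances.
Regularity and linear independence are open conditions.
This proves the first claim.

Let $W \subseteq \A(G)$ be the set of instances with $r$ such solutions.
It is the projection of a set of tuples $(\Phi', p^{(1)}, \dots, p^{(r)})$ defined by polynomial equations and by the nonvanishing of minors.
By Chevalley's theorem~\cite[Ex.~II.3.19]{Hart}, $W$ is constructible, that is, a finite union of differences of algebraic sets.
By the first claim, $W$ contains a Euclidean ball, and so it lies in no proper algebraic subset of $\A(G)$.
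Hence one of the differences is the complement of a proper algebraic subset. \qed

By Lemma~\ref{lemma:persist}, a generic instance has $B(G)$ linearly independent solutions.
This shows that $B(G) \le R(G)$.
We now verify the five properties in turn.

{\bf Property} \textsf{P1}:
Let $F$ be a knot of $G_b$, and regard it as a set of clauses of $G$.
Since $e_{1-b} \notin F$, we have $d_F(v) \le 1$.
The values of $d_F$ at all other qubits are unchanged, and so $F$ is a knot of $G$.

{\bf Property} \textsf{P2}:
A matching of $G$ that assigns $v$ to $e_{1-b}$ restricts to a matching of $G_b$.
A matching that does not use $v$ restricts to both graphs.

{\bf Property} \textsf{P3}:
For every $F \subseteq E$, we have
$$
2 - d_F(v) = \mathbf{1}[e_1 \notin F] + \mathbf{1}[e_0 \notin F],
$$
where an absent clause belongs to no $F$.
Substituting this into (\ref{eq:chi}) produces two sums, which are $\chi(G_0)$ and $\chi(G_1)$.

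{\bf Property} \textsf{P4}:
Call an instance on $G$ {\em split} if each $e_b$ that is present has the form
$$
\phi_{e_b} = \bra{b}_v \otimes \gamma_b,
$$
where $\gamma_b$ is a functional on $\Hs_{N(e_b) \setminus \{v\}}$.
In other words, half of the coefficients of each clause at $v$ are set to zero.
A split instance $\Phi$ determines an instance $\Phi_b$ on $G_b$, consisting of $\gamma_b$ (if $e_b$ is present) and the clauses that avoid $v$.

Write an arbitrary state as $\psi = \ket{0}_v \otimes \psi_0 + \ket{1}_v \otimes \psi_1$.
It satisfies $e_b$ exactly when $\psi_b$ satisfies $\gamma_b$.
It satisfies a clause that avoids $v$ exactly when both $\psi_0$ and $\psi_1$ do.
Hence
\begin{equation}
S(\Phi) = \big(\ket{0}_v \otimes S(\Phi_0)\big) \oplus \big(\ket{1}_v \otimes S(\Phi_1)\big).
\label{eq:sum}
\end{equation}

The split instances form a vector space, and $\Phi \mapsto \Phi_b$ is a linear map from this space onto $\A(G_b)$.
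The preimage of a proper algebraic subset under such a map is again a proper algebraic subset.
We can therefore choose a split instance for which $\Phi_0$ and $\Phi_1$ are both generic.
For this choice, (\ref{eq:R}) and (\ref{eq:sum}) give
$$
R(G) \le \dim S(\Phi) = R(G_0) + R(G_1).
$$

{\bf Property} \textsf{P5}:
As above, choose a split instance for which $\Phi_0$ and $\Phi_1$ are generic.
By Lemma~\ref{lemma:persist}, each $\Phi_b$ has a list $\mathcal{L}_b$ of $B(G_b)$ linearly independent regular product solutions.
Let $g_b(p)$ be the polynomial obtained from $\gamma_b$ as in (\ref{eq:f}).
We first arrange that, whenever $e_{1-b}$ is present,
\begin{equation}
g_{1-b}(p) \neq 0 \quad \textrm{for all } p \in \mathcal{L}_b.
\label{eq:corner}
\end{equation}

For $b=0$, this condition excludes finitely many hyperplanes of functionals $\gamma_1$, so it can be met by an arbitrarily small change of $\gamma_1$.
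This change does not affect $\Phi_0$ or $\mathcal{L}_0$, and we update $\mathcal{L}_1$ using Lemma~\ref{lemma:persist}.
We then meet the condition for $b=1$ by changing $\gamma_0$, which does not affect $\Phi_1$ or $\mathcal{L}_1$.
If this second change is small enough, then Lemma~\ref{lemma:persist} moves $\mathcal{L}_0$ so little that the condition for $b=0$ still holds.

Now extend each $p \in \mathcal{L}_b$ by setting $p_v = \ket{b}$.
By (\ref{eq:sum}), the result is a product solution of $\Phi$.
Writing $p_v = (x_0,x_1)$, we have $f_{e_0} = x_0 g_0$ and $f_{e_1} = x_1 g_1$.
Consider the Jacobian at the extended solution, where $x_b = 1$ and $x_{1-b} = 0$.
Deleting the column of $x_b$ leaves the matrix
$$
\left[ \begin{array}{cc} J_b & 0 \\ 0 & g_{1-b}(p) \end{array} \right].
$$
Here $J_b$ is the Jacobian for $\Phi_b$ at $p$, the last row belongs to $e_{1-b}$, and the last column belongs to $x_{1-b}$.
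If $e_{1-b}$ is absent, then the last row is omitted.
Since $J_b$ has full row rank, (\ref{eq:corner}) shows that the whole matrix has full row rank.
This is the counterpart of the bordering step in~\cite[Lemma~2]{DWBSB}: the clause matched to $v$ supplies the nonzero corner entry.

All of the extended solutions are therefore regular.
The two lists lie in different summands of (\ref{eq:sum}), so together they are linearly independent.
This proves \textsf{P5}. \qed

\section{Discussion}
\label{sec:discussion}

We have shown that Hall's condition decides generic quantum satisfiability on every knot-free graph, and that this determines the threshold of random quantum 3-SAT.
The same recursion shows that the product solutions span the solution space throughout the satisfiable phase.

Bounding a generic dimension by a special choice of clauses is an idea from~\cite{LMSS}, and~\cite{BMR} uses direct sum decompositions to evaluate tree-shaped gadgets.
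The extra strength of our argument comes from its adaptivity.
Property \textsf{P4} returns us to generic instances on $G_0$ and $G_1$, so a single clause can later be specialized in different ways in different branches.
One classical formula on the same graph does not have this freedom.
The alternation between dividing the clauses and selecting a branch is reminiscent of Spencer's tenure game~\cite{Spencer}.

Two questions remain open.
First, Theorems~\ref{theo:ach}, \ref{theo:cnv}, and~\ref{theo:all} hold for clauses of any size, but our exclusion of knots uses $k=3$.
For this value a knot must be almost $3$-regular, whereas for larger $k$ it can have many qubits of degree one.
We do not determine whether an entangled phase exists for $k = 4,5,6$.
Second, our converse shows that the sum of the projectors has positive ground energy above $\alpha^*$, but it gives no quantitative lower bound on that energy.

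\appendices

\section{Proof of Theorem~\ref{theo:main}}
\label{app:main}

Set $M := \lfloor 4n/3 \rfloor$, and note that $M \ge n+1$.

\begin{LEMM}
\label{lemma:noknot}
The graph $G^{(M)}$ is knot-free with probability $1 - O(1/n)$.
\end{LEMM}

Condition on any sequence of supports for which $G^{(M)}$ is knot-free.
Then $G^{(m)}$ is knot-free for every $m \le M$.
The coefficients are independent of the supports, so Theorems~\ref{theo:ach} and~\ref{theo:cnv} show that both numbered statements hold with probability one for all $m \le M$.
In particular, $\Phi^{(n+1)}$ is unsatisfiable, because $n+1$ clauses cannot be matched to $n$ qubits.
For $m > M$ there is therefore neither a nonzero solution nor a matching, and both statements hold again.
The limit now follows from the matching threshold quoted after (\ref{eq:alpha}).

{\bf Proof of Lemma~\ref{lemma:noknot}:}
Put the support of each clause in a uniformly random order, so that a clause has three {\em slots}, each holding a qubit.
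Suppose that $F$ is a knot with $s$ clauses.
Since $h(F) \ge 1$, we have $s \ge 3$.
Since $h(F) \ge s-1$, we have $s \le n+1$, and there are $s-1$ qubits that each occupy at least three of the $3s$ slots of $F$.

There are $\binom{M}{s}$ choices for $F$ and $\binom{n}{s-1}$ choices for these qubits.
There are $(3s)!/6^s$ ways to give each of the qubits three slots, with three slots left over.
Given the contents of any other slots, a slot holds a prescribed qubit with probability at most $1/(n-2)$.
Hence the probability $\pi_s$ that a knot with $s$ clauses exists satisfies
\begin{equation}
\pi_s \le \binom{M}{s} \binom{n}{s-1} \frac{(3s)!}{6^s} \, (n-2)^{-3(s-1)}.
\label{eq:union}
\end{equation}

Below, $C$ denotes an absolute constant that may change from line to line.
Using $1-x \le e^{-x}$ in each falling factorial, we have
\begin{align*}
\binom{M}{s} &\le \frac{(4n/3)^s}{s!} \exp\Big(-\frac{3s(s-1)}{8n}\Big), \\
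\binom{n}{s-1} &\le \frac{s\, n^{s-1}}{s!} \exp\Big(-\frac{(s-1)(s-2)}{2n}\Big).
\end{align*}
Because $s \le n+1$, the product of the two exponentials is at most $C e^{-7s^2/(8n)}$, and also $(n-2)^{-3(s-1)} \le C n^{-3(s-1)}$.
The multinomial theorem gives $(3s)! \le 27^s (s!)^3$.
Inserting these bounds into (\ref{eq:union}), and then using $s! \le e \sqrt{s}\,(s/e)^s$, we obtain
$$
\pi_s \le C n^2 s \cdot s! \Big(\frac{6}{n}\Big)^s e^{-7s^2/(8n)} \le C n^2 s^{3/2} \, q(s/n)^s,
$$
where
$$
q(\beta) := \frac{6\beta}{e}\, e^{-7\beta/8}.
$$
For $\beta \ge 0$, we have $q(\beta) \le 3\beta$.
Moreover, $q$ is largest at $\beta = 8/7$, where it equals $48/(7e^2) < 0.93$.
We apply the first bound to three of the factors in $q(s/n)^s$ and the second bound to the others.
This yields
$$
\sum_{s=3}^{n+1} \pi_s \le \frac{C}{n} \sum_{s \ge 3} s^{9/2} (0.93)^{s-3} = O(1/n),
$$
which proves the lemma. \qed

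\section{Proof of Theorem~\ref{theo:all}}
\label{app:all}

We use the Koszul complex on a product of projective lines, in the way that is familiar from the theory of multigraded resultants~\cite{WZ}.
Suppose that $\Phi$ has no product solution.
We will show that $S(\Phi) = \{0\}$.

Let $Y := (\mathbb{P}^1)^\Lambda$.
For $F \subseteq E$, let $L_F$ be the line bundle on $Y$ that has degree $1 - d_F(v)$ on the factor $v$, and set
$$
K_j := \bigoplus_{|F| = j} L_F, \qquad 0 \le j \le m.
$$
The global sections of $K_0$ are the multilinear forms in $p$, that is, the functionals on $\Hs_\Lambda$.
Those of $L_{\{e\}}$ are the functionals on $\Hs_{\Lambda \setminus N(e)}$.
Multiplication by the polynomials $f_e$ defines a map
$$
\mu : H^0(K_1) \to H^0(K_0),
$$
whose image is spanned by the functionals $\phi_e \otimes \eta$ with $e \in E$ and $\eta$ arbitrary.
The annihilator of this image is $S(\Phi)$, so it suffices to prove that $\mu$ is surjective.

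The $f_e$ have no common zero on $Y$, so near each point one of them is a unit.
Their twisted Koszul complex
$$
0 \to K_m \to \cdots \to K_1 \to K_0 \to 0
$$
is therefore an exact sequence of sheaves.
Let $Z_0 := K_0$, and let $Z_j$ be the kernel of $K_j \to K_{j-1}$ for $1 \le j \le m$.
Then $Z_m = 0$, and we have short exact sequences
$$
0 \to Z_j \to K_j \to Z_{j-1} \to 0.
$$
The long exact cohomology sequence for $j=1$ embeds $\mathrm{coker}\,\mu$ into $H^1(Z_1)$.
For $j \ge 2$, it embeds $H^{j-1}(Z_{j-1})$ into $H^j(Z_j)$, provided that
\begin{equation}
H^{j-1}(K_j) = 0.
\label{eq:vanish}
\end{equation}

On $\mathbb{P}^1$, the bundle $\Os(1-d)$ has only $H^0$ when $d \le 1$, no cohomology when $d=2$, and only $H^1$ when $d \ge 3$~\cite[Thm.~III.5.1]{Hart}.
By the K\"unneth formula, $H^i(L_F) \neq 0$ therefore requires that no qubit has $d_F(v) = 2$ and that $i = h(F)$.
If (\ref{eq:vanish}) failed for some $j \ge 2$, then some set $F$ of $j$ clauses would have no qubit with $d_F(v) = 2$ and would have $h(F) = j-1 \ge 1$.
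This set would be a knot.
Hence (\ref{eq:vanish}) holds for all $2 \le j \le m$, and $\mathrm{coker}\,\mu$ embeds into $H^m(Z_m) = 0$.
This proves the first assertion.

Now let the clauses be independent and diffuse.
If (\ref{eq:hall}) holds, then every instance satisfies $\dim S(\Phi) \ge R(G) \ge 1$ by Theorem~\ref{theo:ach}.
Otherwise, choose $F$ with $|F| > |N(F)|$, and impose the equations $f_e = 0$, $e \in F$, one at a time on $(\mathbb{P}^1)^{N(F)}$.
Before each step, select one point on each irreducible component of the current zero set.
As in the cross-validation step of~\cite{DWBSB}, the next clause is independent of these finitely many points, and so with probability one it vanishes at none of them.
Each step thus empties the zero set or lowers its dimension.
After $|N(F)|+1 \le |F|$ steps, the set is empty.
With probability one there is then no product solution, and by the first assertion the instance is unsatisfiable. \qed

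\end{document}
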